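\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\newtheorem{exemple}[equation]{Example}
\newtheorem{contre}[equation]{Counter-example}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}

\def\Ab{{\mathbf A}}\def\Bb{{\mathbf B}}\def\Cb{{\mathbf C}}\def\Db{{\mathbf D}}
\def\Eb{{\mathbf E}}\def\Gb{{\mathbf G}}\def\Hb{{\mathbf H}}\def\Lb{{\mathbf L}}
\def\Mb{{\mathbf M}}\def\Pb{{\mathbf P}}\def\Rb{{\mathbf R}}\def\Tb{{\mathbf T}}
\def\Ub{{\mathbf U}}\def\Vb{{\mathbf V}}\def\Yb{{\mathbf Y}}\def\Zb{{\mathbf Z}}
\def\AM{{\mathbb A}}\def\FM{{\mathbb F}}\def\GM{{\mathbb G}}\def\QM{{\mathbb Q}}
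\def\RM{{\mathbb R}}\def\ZM{{\mathbb Z}}
\def\BC{{\mathcal B}}\def\OC{{\mathcal O}}\def\PC{{\mathcal P}}
\def\XC{{\mathcal X}}\def\ZC{{\mathcal Z}}
\def\Gbt{{\tilde\Gb}}\def\Lbt{{\tilde\Lb}}\def\SL{{\mathbf{SL}}}
\def\Hrm{{\mathrm H}}\def\GG{{\mathrm G\Gamma_c}}
\def\opp{{\mathrm{opp}}}\def\red{{\mathrm{red}}}
\def\eps{\varepsilon}\def\Th{\Theta}\def\om{\omega}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Jordan decomposition of blocks and disconnected reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bonnaf\'e, Dat and Rouquier have related the blocks of a finite reductive group in
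non-defining characteristic to blocks of normalizers of Levi subgroups. Their theorem
concerns connected groups, and its proof requires a certain bimodule to extend. We
establish the Morita equivalence and the splendid Rickard equivalence unconditionally,
for all reductive groups, connected or not. It follows that they are compatible with
arbitrary groups of automorphisms of quasi-simple groups of Lie type, with no cocycle
and no restriction on the prime.

The main ingredient is an exact formula for the composition of the isomorphisms that
compare Deligne-Lusztig varieties attached to different parabolic subgroups. We also
show that the complex of cohomology of a Deligne-Lusztig variety need not extend to
the normalizer, and that this is repaired by multiplying the variety by an affine space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gb$ be a reductive algebraic group over an algebraic closure $\FM$ of $\FM_p$, and
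let $F$ be an endomorphism of $\Gb$ having a Frobenius endomorphism among its powers.
We do {\em not} assume that $\Gb$ is connected, and we put no restriction on
$\Gb/\Gb^\circ$. We fix a prime $\ell\neq p$ and a sufficiently large finite extension $K$
of $\QM_\ell$, with ring of integers $\OC$ and residue field $k$.

To a parabolic subgroup $\Pb=\Vb\rtimes\Lb$ of $\Gb^\circ$ with an $F$-stable Levi
complement $\Lb$ corresponds the Deligne-Lusztig variety
$$\Yb_\Pb=\Yb_\Vb^\Gb=\{g\Vb\in\Gb/\Vb\mid g^{-1}F(g)\in\Vb\cdot F(\Vb)\},$$
on which $\Gb^F$ acts on the left and $\Lb^F$ on the right.

\subsection{Jordan decomposition}\label{se:introjordan}
Let $(\Gb^*,F^*)$ be dual to $(\Gb^\circ,F)$ and let $s\in\Gb^{*F^*}$ be a semisimple
$\ell'$-element. Brou\'e and Michel \cite{BrMi} attach to $s$ a central idempotent
$e_s^{\Gb^{\circ F}}$ of $\OC\Gb^{\circ F}$. We denote by $e_s^{\Gb^F}$ the sum of its
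distinct $\Gb^F$-conjugates. Every block of $\OC\Gb^F$ is a block of
$\OC\Gb^Fe_s^{\Gb^F}$ for some $s$.

Let $\Lb^*$ be the smallest Levi subgroup of $\Gb^*$ containing $C^\circ_{\Gb^*}(s)$, so
that $s$ is isolated in $\Lb^*$. From now on, $\Lb$ is an $F$-stable Levi subgroup of
$\Gb^\circ$ dual to $\Lb^*$, and $\PC$ is the set of parabolic subgroups of $\Gb^\circ$
with Levi complement $\Lb$. For $\Pb\in\PC$, we put
$$e=e_s^{\Lb^F},\qquad N=N_{\Gb^F}(\Lb,e),\qquad
M_\Pb=\Hrm_c^{\dim\Yb_\Pb}(\Yb_\Pb,\OC)e.$$

\begin{theo}\label{th:main}
There are an $(\OC\Gb^Fe_s^{\Gb^F},\OC Ne)$-bimodule $M$ and a bounded complex $C$ of such
bimodules, whose only non-zero cohomology group is $M$, with the following properties.
\begin{itemize}
\item[(a)] The bimodule $M$ induces a Morita equivalence between $\OC\Gb^Fe_s^{\Gb^F}$
and $\OC Ne$. Its restriction to $\Gb^F\times(\Lb^F)^\opp$ is isomorphic to $M_\Pb$, for
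every $\Pb\in\PC$.
\item[(b)] The complex $C$ induces a splendid Rickard equivalence between these algebras.
Its restriction to $\Gb^F\times(\Lb^F)^\opp$ is homotopy equivalent to
$\GG(\Yb_\Pb\times\Eb,\OC)e$, for some $\Pb\in\PC$ and some linear representation $\Eb$ of
$\Lb^F$ over $\FM$.
\item[(c)] Corresponding blocks have isomorphic defect groups and equivalent Brauer
categories. The indecomposable summands of $M$ have self-dual endopermutation sources.
\end{itemize}
\end{theo}

Let us compare this with earlier work. For $\Gb$ connected and
$C_{\Gb^*}(s)\subset\Lb^*$, the Morita equivalence was conjectured by Brou\'e \cite{Br}
and proved by Bonnaf\'e and Rouquier \cite{BR}. The main theorem of Bonnaf\'e, Dat and
Rouquier \cite[Theorem 1.1]{BDR} asserts (a), (b) with $\Eb=0$ and $\Pb$ arbitrary, and the
first half of (c), for connected groups. Even for those groups, Theorem \ref{th:main}
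contains something new, for two reasons.

First, the proof of \cite[Proposition 7.3]{BDR}, which serves to extend the action of
$\Lb^F$ to $N$, is known to be incomplete (see \cite{Ru1}). For connected groups the
extension exists when $N/\Lb^F$ is cyclic, and Ruhstorfer \cite{Ru1} has constructed it
when $\Gb$ is simple and $\ell\nmid q^2-1$. Secondly, the assertion that
$\GG(\Yb_\Pb,\OC)e$ itself extends to $N$ is false for some $\Pb$, already for $\SL_4$ and
$|N/\Lb^F|=2$: see Counter-example \ref{ex:counter}. This is why $\Eb$ appears in (b).

\smallskip
Disconnected groups account for all automorphisms of finite groups of Lie type,
including field automorphisms and exceptional graph automorphisms. This leads to the
following form of the theorem.

\begin{coro}\label{co:aut}
Assume that $\Gb$ is simple and simply connected and that $\Gb^F$ is quasi-simple. Let
$\Gamma$ be any finite group containing $\Gb^F$ as a normal subgroup, and let $b$ be the
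sum of the distinct $\Gamma$-conjugates of $e_s^{\Gb^F}$. Let $\Gamma_s$ be the group of
elements of $\Gamma$ that fix $e$ and act on $\Gb^F$ as a bijective endomorphism of $\Gb$
commuting with $F$ and stabilizing $\Lb$. Then $\OC\Gamma b$ and $\OC\Gamma_se$ are Morita
equivalent and splendidly Rickard equivalent.
\end{coro}

The closest result is due to Ruhstorfer \cite[Theorem B]{Ru2}. It is a Morita equivalence,
for a Levi subgroup whose dual contains also $C_{\Gb^*}(s)^{F^*}$, and for a specific
extension of $\Gb^F$ by diagonal automorphisms, a root of $F$ and one further automorphism
of order prime to $\ell$. Other special cases are found in \cite{EEKLS}, and in \cite{Fa} at
the price of a central extension.

In another direction, Eteve \cite{Et} uses categorical traces to identify the modules in a
series with the unipotent modules of an endoscopic group, compatibly with automorphisms,
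when $\Gb$ is connected and $\ell$ is not a torsion prime for $\Gb^*$. His theorem covers
isolated elements, about which ours says nothing. Ours covers all primes $\ell\neq p$ and all
disconnected groups, and it provides splendid equivalences.

\subsection{Transitivity of the change of parabolic subgroup}
Given $\Pb_0,\Pb_1\in\PC$, a canonical isomorphism of bimodules
$\Th_{\Pb_0,\Pb_1}:M_{\Pb_1}\to M_{\Pb_0}$ is constructed in \cite[\S 6]{BDR}. It is
observed in \cite[Remark 6.10]{BDR} that these isomorphisms are not always transitive, and
the question is raised of deciding when they are. We answer it for the series considered
here.

Write $\Vb_i$ for the unipotent radical of $\Pb_i$, $\Vb_i^-$ for that of the opposite
parabolic subgroup, and $\Vb_i'=F(\Vb_i)$. Put
$$\eps(\Vb_0,\Vb_1,\Vb_2,\Vb_3)=(-1)^{\dim(\Vb_0\cap\Vb_1^-\cap\Vb_2\cap\Vb_3^-)}.$$
Let $\kappa(\Vb_0,\Vb_1,\Vb_2)$ be the degree of $F$, viewed as a morphism from
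$\Vb_0\cap\Vb_1^-\cap\Vb_2$ onto its image. This is a power of $p$. It equals
$q^{\dim(\Vb_0\cap\Vb_1^-\cap\Vb_2)}$ if $F$ is a Frobenius endomorphism over $\FM_q$.

\begin{theo}\label{th:comp}
Given $\Pb_0,\Pb_1,\Pb_2\in\PC$, we have
$$\Th_{\Pb_0,\Pb_1}\circ\Th_{\Pb_1,\Pb_2}=
\gamma(\Vb_0,\Vb_1,\Vb_2)\,\kappa(\Vb_0,\Vb_1,\Vb_2)\,\Th_{\Pb_0,\Pb_2},$$
where
$\gamma(\Vb_0,\Vb_1,\Vb_2)=\eps(\Vb_0,\Vb_1,\Vb_2,\Vb_0')\,
\eps(\Vb_1,\Vb_2,\Vb_0',\Vb_1')\,\eps(\Vb_2,\Vb_0',\Vb_1',\Vb_2')$.
\end{theo}

The obstruction to an action of $N$ on $M_\Pb$ takes its values {\it a priori} in the group
of automorphisms of this bimodule. Theorem \ref{th:comp} shows that it is an explicit scalar
cocycle, and we then prove that this cocycle is always a coboundary.

The idea of making $N$ act by renormalizing the maps $\Th$ is due to Kaletha
\cite[\S 2]{Ka}. He works with $\overline{\QM}_\ell$-coefficients and with $\Lb$ an elliptic
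maximal torus, and shows that the obstruction vanishes for the disconnected groups arising
in his construction of supercuspidal $L$-packets.

\subsection{Structure of the article}
The results of \cite{BR} and \cite{BDR} that we need are recalled in \S\ref{se:notations}
or where they are used. None of them depends on Proposition 7.3 or on Theorem A.4 of
\cite{BDR}.

Theorem \ref{th:comp} is proved in \S\ref{se:composition}, by reduction to a computation in
$\SL_2$. In \S\ref{se:action}, we trivialize the cocycle and obtain a Morita equivalence.
The splendid equivalence is constructed in \S\ref{se:splendid}: we let a Sylow
$\ell$-subgroup of $N$ act on a variety $\Yb_\Pb\times\Eb$, chosen so that the dimensions of
the fixed point sets are invariant under conjugation in $N$. An appendix contains the
required facts on complexes of $\ell$-permutation modules.

\section{Notations}\label{se:notations}

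\subsection{Modules}
The letter $\Lambda$ stands for $K$, $\OC$ or $k$. We allow ourselves to replace $K$ by a
finite extension. Given a finite group $X$ acting on a set, $X_x$ is the stabilizer of a
point $x$. Given an $\ell$-subgroup $R$ of $X$, we write $\Br_R$ for the Brauer functor and
$\br_R$ for the Brauer morphism. We write $C^\red$ for the complex obtained from a bounded
complex $C$ by removing its contractible direct summands.

Let $H$ be a subgroup of a finite group $G$ and let
$\Delta H=\{(h,h^{-1})\mid h\in H\}\subset G\times H^\opp$. A bounded complex $C$ of
$(\OC G,\OC H)$-bimodules is {\em splendid} if the terms of $C^\red$ are sums of
$\ell$-permutation modules with a vertex in $\Delta H$. It induces a {\em Rickard
equivalence} between direct factors $A$ of $\OC G$ and $B$ of $\OC H$ if its terms are
$(A,B)$-bimodules, projective on each side, and the canonical maps from $B$ to
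$\End^\bullet_A(C)$ and from $A$ to $\End^\bullet_{B^\opp}(C)$ are homotopy equivalences of
complexes of bimodules.

\subsection{Varieties}\label{se:varieties}
Let $\Yb$ be a quasi-projective variety over $\FM$ with an action of a finite group $X$.
Rickard \cite{Ri1} has defined a bounded complex $\GG(\Yb,\OC)$ of $\ell$-permutation
$\OC X$-modules, unique up to homotopy, which computes $\Hrm_c^*(\Yb,\OC)$ and satisfies
$\Br_R\GG(\Yb,\OC)\simeq\GG(\Yb^R,k)$ for every $\ell$-subgroup $R$.

We fix an isomorphism $\ZM_\ell(1)\simeq\ZM_\ell$ and omit Tate twists. A flat morphism
$\pi:\Yb\to\Zb$ with fibers of pure dimension $d$ has a trace
$\Tr_\pi:R\pi_!\Lambda[2d]\to\Lambda$, which induces a map
$\Hrm_c^*(\Yb,\Lambda)\to\Hrm_c^{*-2d}(\Zb,\Lambda)$. Traces are compatible with base change
and with composition \cite[XVIII, Th\'eor\`eme 2.9]{SGA}. They factor through
$R^{2d}\pi_!\Lambda$, so identities between them can be checked on fibers. The trace of a
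reduced fiber is the sum of the traces of its irreducible components. Pulling back along a
finite morphism of degree $m$ between irreducible varieties of dimension $d$ multiplies the
trace by $m$.

\subsection{Rational series}
We follow \cite[\S 4.A]{BDR}. Let $\Tb$ be an $F$-stable maximal torus of $\Lb$. We denote by
$\Phi^\vee$ and $\Phi_\Lb^\vee$ the coroot systems of $\Gb^\circ$ and $\Lb$ relative to $\Tb$.
Choose a sufficiently divisible $d>0$, so that $F^d(t)=t^{q_d}$ on $\Tb$ for some power $q_d$
of $p$, and choose a generator $\zeta$ of $\FM_{q_d}^\times$. For $\lambda\in Y(\Tb)$ and
$\mu\in\FM^\times$, put
\begin{equation}\label{eq:norm}
\nu_\lambda(\mu)=\prod_{i=0}^{d-1}F^i(\lambda(\mu)),\qquad\text{so that}\qquad
F(\nu_\lambda(\mu))=\nu_\lambda(\mu)\,\lambda(\mu^{q_d-1}).
\end{equation}
A character $\theta$ of $\Tb^F$ gives a character
$\theta^Y:\lambda\mapsto\theta(\nu_\lambda(\zeta))$ of $Y(\Tb)$. We put
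$\Phi^\vee(\theta)=\Phi^\vee\cap\ker\theta^Y$. If $\theta$ corresponds to $t\in\Gb^{*F^*}$,
this is the root system of $C^\circ_{\Gb^*}(t)$.

Rational series of pairs $(\Tb,\theta)$ can be described without the dual group
\cite[Proposition 4.1]{BDR}, so they are permuted by automorphisms commuting with $F$,
compatibly with their idempotents. Let $\XC$ be the rational series of $\Lb$ attached to $s$.
The pairs $(\Tb,\theta^Y)$ for $(\Tb,\theta)\in\XC$ are all conjugate under $\Lb$, and the
definition of $\Lb^*$ means that
\begin{equation}\label{eq:minimal}
\Phi^\vee_\Lb=\Phi^\vee\cap\RM\Phi^\vee(\theta)\qquad\text{for all }(\Tb,\theta)\in\XC.
\end{equation}
A rational series of an $F$-stable Levi subgroup is {\em regular} (relative to the ambient
group) if $\Phi^\vee(\theta)$ consists of coroots of that Levi subgroup for each pair
$(\Tb,\theta)$ in the series. Thus $\XC$ is regular.

\subsection{Deligne-Lusztig varieties}\label{se:DL}
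We have $\Yb_\Vb^\Gb=\Gb^F\times_{\Gb^{\circ F}}\Yb_\Vb^{\Gb^\circ}$, a smooth variety of
dimension $\dim\Vb-\dim(\Vb\cap F(\Vb))$. We shall use the following facts.
\begin{itemize}
\item[(R1)] The part of $\Hrm_c^i(\Yb_\Vb^\Gb,\Lambda)$ cut out by the idempotent of a regular
$\ell'$-series of the Levi complement vanishes for $i\neq\dim\Yb_\Vb^\Gb$
\cite[Th\'eor\`eme 11.7]{BR}. In particular, $M_\Pb$ is free over $\OC$.
\item[(R2)] If $\Gb$ is connected and $C_{\Gb^*}(s)\subset\Lb^*$, then $M_\Pb$ induces a Morita
equivalence between $\OC\Gb^Fe_s^{\Gb^F}$ and $\OC\Lb^Fe$ \cite[Th\'eor\`eme B$'$]{BR}.
\item[(R3)] The group $N_\Pb=N\cap N_\Gb(\Pb)$ acts on $\Yb_\Pb$ by right multiplication. An
$\ell$-subgroup of $\Gb^F\times N_\Pb^\opp$ with a fixed point in $\Yb_\Pb$ is
$(\Gb^F\times1)$-conjugate to $\Delta Q$ for some $Q\le N_\Pb$. For every $\ell$-subgroup $Q$
of $N_\Pb$, the group $C_\Gb(Q)$ is reductive, $C_\Pb(Q)$ is a parabolic subgroup of it with
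unipotent radical $C_\Vb(Q)$ and Levi complement $C_\Lb(Q)$, and
$\Yb_\Pb^{\Delta Q}=\Yb_{C_\Vb(Q)}^{C_\Gb(Q)}$ \cite[Proposition 3.4 and Lemma 3.7]{BDR}.
\item[(R4)] For $Q$ as in (R3), $\br_Q(e)$ is a sum of idempotents of series of
$C^\circ_\Lb(Q)$ that are regular relative to $C_\Gb^\circ(Q)$. This is
\cite[Proposition 4.11 and Theorem 4.14]{BDR}, applied to the Levi complement $\Lb Q$ of
$\Pb Q$.
\end{itemize}

\section{Composition of the intertwining isomorphisms}\label{se:composition}

This section is devoted to Theorem \ref{th:comp}. Each variety below is obtained from its
analogue for $\Gb^\circ$ by applying $\Gb^F\times_{\Gb^{\circ F}}-$, so $\Gb$ can be assumed
connected in the proofs.

\subsection{Paths}
We recall the constructions of \cite[\S 6.A]{BDR}. Let $\Mb$ be either $\Lb$ or an $F$-stable
maximal torus of $\Lb$. A {\em path} for $\Mb$ is a sequence
$\Vb_\bullet=(\Vb_0,\dots,\Vb_r)$, $r\ge1$, of unipotent radicals of parabolic subgroups of
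$\Gb^\circ$ with Levi complement $\Mb$, such that $\Vb_r=F(\Vb_0)$. We put
$$\Yb_{\Vb_\bullet}=\{(g_0\Vb_0,\dots,g_r\Vb_r)\mid g_i^{-1}g_{i+1}\in\Vb_i\Vb_{i+1}
\text{ for }0\le i<r,\quad g_r\Vb_r=F(g_0\Vb_0)\}$$
and $\Hrm(\Vb_\bullet)=\Hrm_c^*(\Yb_{\Vb_\bullet},\Lambda)$, a
$(\Lambda\Gb^F,\Lambda\Mb^F)$-bimodule.

Let $0<j<r$ and let $c_j\Vb_\bullet$ be the path obtained by deleting $\Vb_j$. The condition
$g_{j-1}^{-1}g_{j+1}\in\Vb_{j-1}\Vb_{j+1}$ defines a closed subvariety $\Yb^j_{\Vb_\bullet}$
of $\Yb_{\Vb_\bullet}$. Forgetting $g_j\Vb_j$ gives a morphism
$\pi_j:\Yb^j_{\Vb_\bullet}\to\Yb_{c_j\Vb_\bullet}$. By \cite[Proposition 5.2]{BDR}, it is a base
change of
$$\Gb/(\Vb_{j-1}\cap\Vb_j\cap\Vb_{j+1})\longrightarrow\Gb/(\Vb_{j-1}\cap\Vb_{j+1}),$$
so it is smooth with fibers $\Vb_{j-1}\cap\Vb_j^-\cap\Vb_{j+1}$. Restriction to
$\Yb^j_{\Vb_\bullet}$ followed by $\Tr_{\pi_j}$ is a morphism of bimodules
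$$\Psi_{\Vb_j}:\Hrm(\Vb_\bullet)\longrightarrow\Hrm(c_j\Vb_\bullet).$$
We index it by the term that is deleted. The following is a special case of
\cite[Theorem 6.2]{BDR}.
\begin{itemize}
\item[(R5)] Let $t\in\Mb^{*F^*}$ be semisimple of order invertible in $\Lambda$. If $t$ has the
same centralizer in the unipotent radicals dual to $\Vb_{j-1}$, $\Vb_j$ and $\Vb_{j+1}$, then
$\Psi_{\Vb_j}$ maps $\Hrm(\Vb_\bullet)e_t^{\Mb^F}$ isomorphically onto
$\Hrm(c_j\Vb_\bullet)e_t^{\Mb^F}$.
\end{itemize}
For $\Mb=\Lb$ and $t=s$, these centralizers are trivial, so (R5) applies to all deletions.

The shift $(g_0,\dots,g_r)\mapsto(g_1,\dots,g_r,F(g_1))$ induces an equivalence of \'etale
sites, hence an isomorphism
$$\sigma:\Hrm(\Vb_1,\dots,\Vb_r,F(\Vb_1))\xrightarrow{\ \sim\ }\Hrm(\Vb_0,\dots,\Vb_r).$$
Taking $\Lambda=\OC$, we have $M_{\Pb_i}=\Hrm(\Vb_i,\Vb_i')e$, and $\Th_{\Pb_0,\Pb_1}$ is
defined by
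\begin{equation}\label{eq:theta}
\Th_{\Pb_0,\Pb_1}\circ\Psi_{\Vb_0'}=\Psi_{\Vb_1}\circ\sigma
\qquad\text{on }\Hrm(\Vb_1,\Vb_0',\Vb_1')e.
\end{equation}

We say that a triple $(\Ab,\Bb,\Cb)$ of unipotent radicals is {\em aligned} if
$\Ab\cap\Bb^-\cap\Cb=1$. In that case $\Bb=(\Bb\cap\Ab)(\Bb\cap\Ab^-)\subset\Ab\cdot\Cb$.

\begin{lem}\label{le:formal}
Let $\Vb_\bullet$ be a path.
\begin{itemize}
\item[(a)] The deletions of two non-consecutive terms commute.
\item[(b)] If $2\le j<r$, then $\Psi_{\Vb_j}\sigma=\sigma\Psi_{\Vb_j}$.
\item[(c)] If $r\ge2$, then
$\Psi_{\Vb_1}\sigma^2=\kappa(\Vb_0,\Vb_1,\Vb_2)\,\sigma\Psi_{F(\Vb_1)}$.
\item[(d)] If $\Ab,\Bb,\Cb,\Db$ are consecutive terms and one of the triples $(\Ab,\Bb,\Cb)$,
$(\Bb,\Cb,\Db)$ is aligned, then $\Psi_\Cb\Psi_\Bb=\Psi_\Bb\Psi_\Cb$.
\end{itemize}
\end{lem}

\begin{proof}
By \S\ref{se:varieties}, a composition of two deletions is the restriction to a closed
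subvariety, followed by the trace of the map that forgets two coordinates. In (a), this
subvariety is $\Yb^i_{\Vb_\bullet}\cap\Yb^j_{\Vb_\bullet}$ for both orders. In (d), it is also
independent of the order, by \cite[Corollary 5.4]{BDR}; this is \cite[Lemma 6.14]{BDR}.

In (b), the shift does not alter the three coordinates involved in the deletion, and the
statement follows by base change. In (c), the double shift applies $F$ to these three
coordinates. It therefore matches the two closed subvarieties, and it lies over the shift of
$c_1\Vb_\bullet$. On fibers, it is the map
$F:\Vb_0\cap\Vb_1^-\cap\Vb_2\to F(\Vb_0\cap\Vb_1^-\cap\Vb_2)$, whose degree is
$\kappa(\Vb_0,\Vb_1,\Vb_2)$.
\end{proof}

\subsection{Consecutive deletions}
The failure of (d) in general is measured by $\eps$.

\begin{prop}\label{pr:sign}
Let $\Ab,\Bb,\Cb,\Db$ be consecutive terms of a path $\Vb_\bullet$ for $\Lb$ and let
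$\Lambda=\OC$. On $\Hrm(\Vb_\bullet)e$, we have
\begin{equation}\label{eq:sign}
\Psi_\Cb\Psi_\Bb=\eps(\Ab,\Bb,\Cb,\Db)\,\Psi_\Bb\Psi_\Cb.
\end{equation}
\end{prop}

We first treat tori, with $\Lambda=K$. Fix an $F$-stable maximal torus $\Tb$ of $\Lb$, a Borel
subgroup $\Tb\Ub$ of $\Lb$ with unipotent radical $\Ub$, and a character $\theta$ of $\Tb^F$
with $\Phi^\vee(\theta)\subset\Phi^\vee_\Lb$. Let $e_\theta\in K\Tb^F$ be its idempotent. Let
$\BC$ be the set of unipotent radicals of Borel subgroups of $\Gb^\circ$ containing $\Tb\Ub$.
By (R5), the deletion of the middle one of three consecutive terms in $\BC$ is bijective on
$e_\theta$-parts.

We call $(\Ab,\Bb,\Cb,\Db)\in\BC^4$ {\em good} if \eqref{eq:sign} holds on
$\Hrm(\Vb_\bullet)e_\theta$ for every path $\Vb_\bullet$ for $\Tb$ in which these are
consecutive terms. If $(\Ab,\Bb,\Cb)$ or $(\Bb,\Cb,\Db)$ is aligned, then $\eps=1$ and the
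quadruple is good by Lemma \ref{le:formal}(d). We call $\Ab$ and $\Bb$ {\em adjacent} if
$\Ab\cap\Bb^-$ is a single root subgroup $\Ub_\alpha$.

\begin{lem}\label{le:rankone}
If $\Ab,\Bb\in\BC$ are adjacent, then $(\Ab,\Bb,\Ab,\Bb)$ is good.
\end{lem}

\begin{proof}
Here $\eps=-1$, so we must show that the sum of the two ways of deleting the two middle
terms vanishes on the $e_\theta$-part. We shall factor this sum through the cohomology of an
auxiliary variety $\Zb$.

Put $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and
$v(y)=\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$. Let $\varphi:\SL_2\to\Gb$ be
a root homomorphism, mapping $u(\FM)$ to $\Ub_\alpha$ and $v(\FM)$ to $\Ub_{-\alpha}$. Its image
normalizes $\Rb=\Ab\cap\Bb$, and $\Ab=\Rb\rtimes\Ub_\alpha$, $\Bb=\Rb\rtimes\Ub_{-\alpha}$. We
identify $\SL_2/v(\FM)$ with $\AM^2\setminus\{0\}$ by taking the second column. We let $\Ab$ act
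on it through $\Ab/\Rb\simeq u(\FM)$ and put
$$\ZC=\Gb\times_\Ab(\AM^2\setminus\{0\}).$$
A point $[g,m]$ of $\ZC$, with $m\in\SL_2$, has two well-defined {\em ends}, $g\Ab$ and
$g\varphi(m)\Bb$.

The four coordinates of a point of $\Yb_{\Vb_\bullet}$ that correspond to $\Ab,\Bb,\Ab,\Bb$ have
the form
$$g\Ab,\qquad g\varphi(u(x))\Bb,\qquad g\varphi(u(x)v(y))\Ab,\qquad
g\varphi(u(x)v(y)u(z))\Bb.$$
This identifies the variety of all such chains with $\Gb\times_\Ab\AM^3$, where $\Ab$ acts by
translations on $x$. The second column of $u(x)v(y)u(z)$ defines an $\Ab$-equivariant map
$$\AM^3\longrightarrow\AM^2\setminus\{0\},\qquad(x,y,z)\longmapsto(z+x(1+yz),\,1+yz).$$
Its fiber over $(a,b)$ is isomorphic to the plane curve $yz=b-1$ if $b\neq0$, and is the line
$z=a$, $y=-a^{-1}$ if $b=0$. As the source and target are smooth, the map is flat.

Define $\Zb$ in the same way as $\Yb_{\Vb_\bullet}$, but with the four coordinates replaced by
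a point of $\ZC$, whose ends play the role of the first and last of them. By base change, we
get a flat morphism $\pi:\Yb_{\Vb_\bullet}\to\Zb$ of relative dimension $1$. Let $\Zb_1$ be the
closed subvariety of $\Zb$ where $b=1$. The locus $b=1$ in $\ZC$ is $\Gb/\Rb$, so $\Zb_1$ is the
variety of the path with both middle terms deleted. Its inverse image under $\pi$ has equation
$yz=0$. Now $y=0$ is the closed condition for deleting the second term, and $z=0$ is the closed
condition for deleting the third. After either deletion, the remaining one removes a repeated
term and comes from an isomorphism of varieties. The trace of the reduced curve $yz=0$ is the
sum of the traces of its two components. Hence the sum of the two composite deletions is
$$\Hrm_c^*(\Yb_{\Vb_\bullet},K)\xrightarrow{\ \Tr_\pi\ }\Hrm_c^{*-2}(\Zb,K)
\longrightarrow\Hrm_c^{*-2}(\Zb_1,K).$$

Conjugation by $t\in\Tb$ lifts to an automorphism $m\mapsto m^t$ of $\SL_2$ with
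$\varphi(m^t)=t^{-1}\varphi(m)t$. So $\Tb\times\GM_m$ acts on $\ZC$ by
$[g,m]\cdot(t,\lambda)=[gt,\,m^t\,\mathrm{diag}(\lambda,\lambda^{-1})]$, and this multiplies the
two ends by $t$ and by $t\alpha^\vee(\lambda)$. Taking $\lambda=1$, we obtain an action of
$\Tb^F$ on $\Zb$ for which the maps above are equivariant.

Put $\nu=\nu_{\alpha^\vee}$. Let $\mu\in\GM_m$ act by $\nu(\mu)$ on the coordinates preceding
$\ZC$, by $(\nu(\mu),\mu^{q_d-1})$ on $\ZC$, and by $F(\nu(\mu))$ on the coordinates following
$\ZC$. By \eqref{eq:norm}, this preserves the equations of $\Zb$. For $\mu=\zeta$, it is the
action of $\nu(\zeta)\in\Tb^F$. Since $\GM_m$ is connected, $\nu(\zeta)$ acts trivially on
$\Hrm_c^*(\Zb,K)$. But $\Ab\cap\Lb=\Bb\cap\Lb$, so $\alpha^\vee\notin\Phi_\Lb^\vee$ and
$\theta(\nu(\zeta))\neq1$. Therefore $\Hrm_c^*(\Zb,K)e_\theta=0$.
\end{proof}

Note that $\eps$ is a $3$-cocycle: for any five unipotent radicals, the product of its values
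on the five quadruples obtained by omitting one term is $1$. Indeed, let $x_i\in\FM_2$ record
whether $\Ub_\alpha\subset\Vb_i$. The pair $\pm\alpha$ contributes
$(x_0+x_1)(x_1+x_2)(x_2+x_3)$ to the exponent of $\eps$, and this is the cup cube of the
$1$-cocycle $x_0+x_1$.

\begin{lem}\label{le:good}
Every element of $\BC^4$ is good.
\end{lem}

\begin{proof}
Consider five consecutive terms in $\BC$ of a path, labelled $0,\dots,4$. Write $[abc]$ for the
map that deletes $a$, then $b$, then $c$. We have $[312]=[132]$ by Lemma \ref{le:formal}(a). The
successive members of the list
$$[132],\quad[123],\quad[213],\quad[231],\quad[321],\quad[312]$$
are compared by \eqref{eq:sign} for the quadruples $0234$, $0123$, $0134$, $1234$ and $0124$
respectively. A path containing $0234$, $0134$ or $0124$ is obtained by one deletion from a path
containing $01234$, and that deletion is bijective on $e_\theta$-parts. Since $\eps$ is a
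cocycle, we get the following rule.
\begin{itemize}
\item[$(*)$] Each of $0234$, $0134$, $0124$ is good as soon as the other four quadruples are.
\end{itemize}

Let $\Ab$ and $\Bb$ be adjacent, with $\Ab\cap\Bb^-=\Ub_\alpha$. Consider first
$(\Ab,\Bb,\Ab,\Db)$. If $\Ub_\alpha\subset\Db$, then $(\Bb,\Ab,\Db)$ is aligned. Otherwise
$(\Ab,\Bb,\Db)$ is aligned, and we apply $(*)$ to $(\Ab,\Bb,\Ab,\Bb,\Db)$: the quadruple $0123$
is good by Lemma \ref{le:rankone} and $1234$, $0234$, $0134$ are good by alignment. So
$(\Ab,\Bb,\Ab,\Db)$ is good in all cases.

Consider next $(\Ab,\Bb,\Cb,\Db)$. If $\Ub_\alpha\not\subset\Cb$, then $(\Ab,\Bb,\Cb)$ is aligned.
Otherwise $(\Bb,\Ab,\Cb)$ is aligned, and we apply $(*)$ to $(\Ab,\Bb,\Ab,\Cb,\Db)$: the
quadruples $0123$ and $0124$ have just been treated, while $1234$ and $0234$ are good by
alignment. So every quadruple that starts with two adjacent terms is good.

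We conclude by induction on $\dim(\Ab\cap\Bb^-)$, the case $\Ab=\Bb$ being aligned. If
$\Ab\neq\Bb$, let $\Ab_1$ be the second term of a minimal gallery from $\Ab$ to $\Bb$. It contains
$\Ab\cap\Bb$, so it lies in $\BC$. In $(\Ab,\Ab_1,\Bb,\Cb,\Db)$, three quadruples start with
adjacent terms and $1234$ is good by induction. By $(*)$, $(\Ab,\Bb,\Cb,\Db)$ is good.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sign}]
By (R1) and (R5), the modules involved are free over $\OC$, so we may take $\Lambda=K$. Every
simple $K\Lb^Fe$-module occurs in some $\Hrm_c^*(\Yb_\Ub^\Lb,K)e_\theta$ where the $\ell'$-part of
$\theta$ belongs to $\XC$, so that $\Phi^\vee(\theta)\subset\Phi_\Lb^\vee$. It is therefore enough
to prove \eqref{eq:sign} after tensoring over $K\Lb^F$ with such a module. The map
$((g_i\Vb_i),l\Ub)\mapsto(g_0l,\dots,g_rl,g_rF(l))$ induces an isomorphism
$$\Yb_{\Vb_\bullet}\times_{\Lb^F}\Yb_\Ub^\Lb\xrightarrow{\ \sim\ }
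\Yb_{(\Ub\Vb_0,\dots,\Ub\Vb_r,F(\Ub)\Vb_r)}$$
which matches the subvarieties $\Yb^j$ and the maps $\pi_j$ for $0<j<r$. This is the isomorphism
used in the proof of \cite[Theorem 6.2]{BDR}, except that we have inserted the term $\Ub\Vb_r$;
that term is aligned with its neighbours, so the variety is unchanged. Since
$\eps(\Ub\Ab,\Ub\Bb,\Ub\Cb,\Ub\Db)=\eps(\Ab,\Bb,\Cb,\Db)$, the result follows from
Lemma \ref{le:good}.
\end{proof}

\subsection{Transitivity}

\begin{proof}[Proof of Theorem \ref{th:comp}]
We write $i$ for $\Vb_i$ and $i'$ for $\Vb_i'$. There are isomorphisms
$$\Hrm(2,0',1',2')e\xrightarrow{\ \sigma\ }\Hrm(1,2,0',1')e
\xrightarrow{\ \sigma\ }\Hrm(0,1,2,0')e.$$
Put $\eps_0=\eps(0,1,2,0')$, $\eps_1=\eps(1,2,0',1')$, $\eps_2=\eps(2,0',1',2')$ and
$\kappa=\kappa(0,1,2)$. On $\Hrm(2,0',1',2')e$, we have
\begin{align*}
\Th_{01}\Th_{12}\Psi_{1'}\Psi_{0'}
&=\Th_{01}\Psi_2\Psi_{0'}\sigma&&\text{by \eqref{eq:theta} and Lemma \ref{le:formal}(b)}\\
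&=\eps_1\,\Th_{01}\Psi_{0'}\Psi_2\sigma&&\text{by \eqref{eq:sign}}\\
&=\eps_1\,\Psi_1\Psi_2\sigma^2&&\text{by \eqref{eq:theta} and Lemma \ref{le:formal}(b)}\\
&=\eps_0\eps_1\,\Psi_2\Psi_1\sigma^2&&\text{by \eqref{eq:sign}}\\
&=\eps_0\eps_1\kappa\,\Psi_2\sigma\Psi_{1'}&&\text{by Lemma \ref{le:formal}(c)}\\
&=\eps_0\eps_1\kappa\,\Th_{02}\Psi_{0'}\Psi_{1'}&&\text{by \eqref{eq:theta}}\\
&=\eps_0\eps_1\eps_2\kappa\,\Th_{02}\Psi_{1'}\Psi_{0'}&&\text{by \eqref{eq:sign}.}
\end{align*}
Since $\Psi_{1'}\Psi_{0'}$ is bijective, the theorem follows.
\end{proof}

Taking $\Pb_0=\Pb_1=\Pb_2$, we see that $\Th_{\Pb,\Pb}=\Id$.

\begin{exemple}
Let $\Gb=\SL_2$, defined over $\FM_q$, and let $\Lb$ be a maximal torus, so that
$\PC=\{\Pb,\Pb^-\}$. Then $\Th_{\Pb,\Pb^-}\Th_{\Pb^-,\Pb}$ is $q$ if $\Lb$ is split and $-q$
otherwise. In the second case both maps are induced by $F$, and we recover the eigenvalue $-q$ of
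$F^2$ on the first cohomology group of the Hermitian curve.
\end{exemple}

\section{Action of the normalizer}\label{se:action}

We show here that $N$ acts on $M_\Pb$ and that this produces a Morita equivalence.

\subsection{Relative roots}\label{se:roots}
Let $\Sigma$ be the set of half-lines of $X(Z(\Lb)^\circ)\otimes\RM$ spanned by the non-zero
restrictions of roots of $\Gb^\circ$. For $\rho\in\Sigma$, let $\Ub_\rho$ be the group generated
by the root subgroups whose root restricts to an element of $\rho$. The groups $\Lb\Ub_\rho$ and
$\Lb\Ub_{-\rho}$ are opposite parabolic subgroups of a Levi subgroup $\Lb_\rho$ of $\Gb^\circ$.
The groups $\Ub_\rho$ are permuted by $F$ and by $N$. The resulting actions on $\Sigma$ commute
with each other and with $-1$. We denote by $N_0\supset\Lb^F$ the kernel of the action of $N$, and
put $\bar N=N/N_0$.

Let $\Omega$ be the set of orbits of $\langle F,-1\rangle$ on $\Sigma$. For $\om\in\Omega$, let
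$A_\om$ be the group of permutations of $\om$ generated by $F$ and $-1$. It is abelian and
transitive, so it acts freely and is its own centralizer. In particular, $N_\om$ acts on $\om$
through $A_\om$. We put $m_\om=\dim\Ub_\rho$ for $\rho\in\om$.

A {\em half} of $\om$ is a subset $x$ such that $\om=x\sqcup-x$. Each $\Pb=\Vb\rtimes\Lb$ in $\PC$
gives a half $\om_\Pb=\{\rho\in\om\mid\Ub_\rho\subset\Vb\}$, and $\Vb$ is the product of the
corresponding groups $\Ub_\rho$, over all $\om$. So $N_0$ acts trivially on $\PC$.

\subsection{Vanishing of the obstruction}
Let $H$ be a finite group acting on a non-empty set $X$, and let $c:X^3\to\bar K^\times$ be an
$H$-invariant cocycle, that is,
$c(x_1,x_2,x_3)c(x_0,x_1,x_3)=c(x_0,x_2,x_3)c(x_0,x_1,x_2)$. For $x\in X$, the map
$(h_0,h_1,h_2)\mapsto c(h_0x,h_1x,h_2x)$ is a homogeneous $2$-cocycle of $H$. Its class
$[c]\in H^2(H,\bar K^\times)$ does not depend on $x$.

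By Theorem \ref{th:comp} and the associativity of composition, $c=\gamma\kappa$ is an
$\bar N$-invariant cocycle on $\PC$. The division into two kinds of orbits in the next proof is
modelled on \cite[\S 2]{LS}.

\begin{lem}\label{le:cocycle}
The class $[\gamma\kappa]\in H^2(\bar N,\bar K^\times)$ is trivial.
\end{lem}

\begin{proof}
Since $\kappa$ is the absolute value of the integer $\gamma\kappa$, both $\kappa$ and $\gamma$ are
cocycles. The morphism $\ZM\to\bar K^\times$, $i\mapsto p^i$, extends to $\QM$, and
$H^2(\bar N,\QM)=0$. So $[\kappa]$ is trivial.

For halves $x_i$ of $\om$, put $x_i'=F(x_i)$,
$\eps_\om(x_0,x_1,x_2,x_3)=(-1)^{|x_0\cap(-x_1)\cap x_2\cap(-x_3)|}$ and
$$\gamma_\om(x_0,x_1,x_2)=\eps_\om(x_0,x_1,x_2,x_0')\,\eps_\om(x_1,x_2,x_0',x_1')\,
\eps_\om(x_2,x_0',x_1',x_2').$$
As for $\eps$, the function $\eps_\om$ is a $3$-cocycle, and it is $A_\om$-invariant. Multiply its
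cocycle identities for
$$(x_0,x_1,x_2,x_3,x_0'),\ \ (x_1,x_2,x_3,x_0',x_1'),\ \ (x_2,x_3,x_0',x_1',x_2'),\ \
(x_3,x_0',x_1',x_2',x_3').$$
The eight factors that omit a first or a last term cancel in pairs. The twelve others give the
cocycle identity for $\gamma_\om$.

We claim that $[\gamma_\om]$ is trivial in $H^2(A_\om,\bar K^\times)$. Recall that this group
vanishes for a cyclic group. If $-1$ is a power of $F$ on $\om$, then $A_\om$ is cyclic and we are
done. Otherwise, an orbit of $F$ is an $F$-stable half of $\om$. Taking it as base point shows that
$[\gamma_\om]$ is inflated from $A_\om/\langle F\rangle$, which has order $2$. This proves the claim.

View $\gamma_\om$ as an $\bar N_\om$-invariant cocycle on $\PC$, via $\Pb\mapsto\om_\Pb$. Its class
is pulled back from $A_\om$, hence trivial. The product of the $\gamma_{\om'}$, for $\om'$ in the
$\bar N$-orbit of $\om$, is the product of the translates of $\gamma_\om$ under
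$\bar N/\bar N_\om$. Its class is the corestriction of $[\gamma_\om]$ from $\bar N_\om$ to $\bar N$,
so it is trivial too. Finally $\gamma=\prod_\om\gamma_\om^{m_\om}$, and $m_\om$ is constant on
$\bar N$-orbits.
\end{proof}

Right multiplication by $n\in N$ is a $\Gb^F$-equivariant isomorphism from the variety of a path
for $\Lb$ to the variety of the conjugate path. It commutes with deletions and shifts. We thus have
maps $M_\Pb\to M_{\Pb^n}$, $m\mapsto mn$, where $\Pb^n=n^{-1}\Pb n$, and
$\Th_{\Pb_0,\Pb_1}(m)n=\Th_{\Pb_0^n,\Pb_1^n}(mn)$.

\begin{prop}\label{pr:action}
Let $\Pb\in\PC$. There is a function $\lambda:\bar N\to\OC^\times$ with $\lambda(1)=1$ such that
$$m\cdot n=\lambda(n)^{-1}\,\Th_{\Pb,\Pb^n}(mn)$$
defines a right action of $N$ on $M_\Pb$. It commutes with $\Gb^F$ and extends the action of $N_0$
by right multiplication.
\end{prop}

\begin{proof}
Put $m*n=\Th_{\Pb,\Pb^n}(mn)$ and $c=\gamma\kappa$. For $a,b\in N$, we have
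$$(m*a)*b=\Th_{\Pb,\Pb^b}\Th_{\Pb^b,\Pb^{ab}}(mab)=c({}^{ab}\Pb,{}^a\Pb,\Pb)\;m*(ab).$$
By Lemma \ref{le:cocycle}, there is an invariant function $\beta$ on $\bar N^2$ with
$c({}^{a_0}\Pb,{}^{a_1}\Pb,{}^{a_2}\Pb)=\beta(a_0,a_1)\beta(a_1,a_2)\beta(a_0,a_2)^{-1}$. Put
$\lambda(a)=\beta(a,1)$. Then $c({}^{ab}\Pb,{}^a\Pb,\Pb)=\lambda(a)\lambda(b)\lambda(ab)^{-1}$ and
$\lambda(1)=c(\Pb,\Pb,\Pb)=1$. We may assume that $\lambda$ takes its values in $K$. As $c$ takes its
values in $\OC^\times$, the valuation of $\lambda$ is a morphism from $\bar N$ to $\ZM$, hence is zero.
\end{proof}

\subsection{Morita equivalence}

\begin{lem}\label{le:frattini}
The stabilizer of $e_s^{\Gb^{\circ F}}$ in $\Gb^F$ is $\Gb^{\circ F}N$.
\end{lem}

\begin{proof}
A maximal torus of $\Gb^*$ containing $s$ lies in $\Lb^*$. So the series of $\Gb^\circ$ attached to
$s$ consists of the $\Gb^{\circ F}$-conjugates of the pairs in $\XC$. In particular, it is stable under
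$N$. Conversely, let $g\in\Gb^F$ stabilize it and let $(\Tb,\theta)\in\XC$. After multiplying $g$ by an
element of $\Gb^{\circ F}$, we have ${}^g(\Tb,\theta)\in\XC$. By \eqref{eq:minimal}, $\Lb$ is determined
by any pair in $\XC$, so ${}^g\Lb=\Lb$. The series ${}^g\XC$ of $\Lb$ meets $\XC$, hence equals it, and
$g\in N$.
\end{proof}

\begin{theo}\label{th:morita}
With the action of Proposition \ref{pr:action}, the bimodule $M_\Pb$ induces a Morita equivalence
between $\OC\Gb^Fe_s^{\Gb^F}$ and $\OC Ne$.
\end{theo}

\begin{proof}
We must show that $M_\Pb$ is a progenerator for $\OC\Gb^Fe_s^{\Gb^F}$ and that the map
$\OC Ne\to\End_{\OC\Gb^F}(M_\Pb)^\opp$ is bijective. Neither statement depends on the choice of
$\lambda$.

\smallskip
$\bullet$ {\em Step 1}: Connected groups. We use a regular embedding $\Gb\subset\Gbt$, as in
\cite[\S 7.C]{BDR}. Put $\Lbt=\Lb Z(\Gbt)$ and $\tilde N=N\Lbt^F$. Let $J$ be a set of
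$\ell'$-elements of $\Gbt^{*F^*}$ lying over $s$, one from each conjugacy class that contains such an
element. Their centralizers are connected and contained in $\Lbt^*$. Put
$\tilde e=\sum_{t\in J}e_t^{\Lbt^F}$. By \cite[Lemma 7.4]{BDR}, we have decompositions into
orthogonal idempotents
$$e_s^{\Gb^F}=\sum_{t\in J}e_t^{\Gbt^F}\qquad\text{and}\qquad
e=\sum_{n\in N/\Lb^F}n\tilde en^{-1}.$$

The reductive group $\Gb\cdot\Gbt^F$ has identity component $\Gb$ and group of fixed points $\Gbt^F$.
Its Deligne-Lusztig variety for $\Vb$ is $\Yb_\Vb^\Gbt$, and $N_{\Gbt^F}(\Lb,e)=\tilde N$.
Proposition \ref{pr:action}, applied to this group, gives an action of $\tilde N$ on
$$\tilde M=\Hrm_c^{\dim\Yb_\Pb}(\Yb_\Vb^\Gbt,\OC)e=\OC\Gbt^F\otimes_{\OC\Gb^F}M_\Pb.$$
It is compatible with the grading by $\Gbt^F/\Gb^F=\tilde N/N$, and the induced action of $N$ on the
identity component $M_\Pb$ is of the form given in Proposition \ref{pr:action}.

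By (R2), $\tilde M\tilde e$ induces a Morita equivalence between $\OC\Gbt^Fe_s^{\Gb^F}$ and
$\OC\Lbt^F\tilde e$. The decomposition of $e$ shows that
$\tilde e\OC\tilde N\tilde e=\OC\Lbt^F\tilde e$ and that $\tilde e$ generates $\OC\tilde Ne$ as a
two-sided ideal. Hence
$\tilde M\simeq\tilde M\tilde e\otimes_{\OC\Lbt^F}\tilde e\OC\tilde N$ induces a Morita equivalence
between $\OC\Gbt^Fe_s^{\Gb^F}$ and $\OC\tilde Ne$. The bijection
$$\OC\tilde Ne\longrightarrow\End_{\OC\Gbt^F}(\tilde M)=\Hom_{\OC\Gb^F}(M_\Pb,\tilde M)$$
is graded, and its identity component is the map $\OC Ne\to\End_{\OC\Gb^F}(M_\Pb)$. The restriction of
$\tilde M$ to $\Gb^F$ is a progenerator for $\OC\Gb^Fe_s^{\Gb^F}$. It is the direct sum of the modules
$M_\Pb l\simeq M_\Pb$, for $l\in\Lbt^F/\Lb^F$. So $M_\Pb$ is a progenerator as well.

\smallskip
$\bullet$ {\em Step 2}: The general case. Let $M^\circ$ be the analogue of $M_\Pb$ for $\Gb^\circ$ and
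let $N^\circ=N\cap\Gb^\circ$. By Step 1, $M_\Pb=\Ind_{\Gb^{\circ F}}^{\Gb^F}M^\circ$ is a progenerator for
$\OC\Gb^Fe_s^{\Gb^F}$. We have
$$\End_{\OC\Gb^F}(M_\Pb)=\bigoplus_{g\in\Gb^F/\Gb^{\circ F}}\Hom_{\OC\Gb^{\circ F}}(M^\circ,gM^\circ).$$
A summand vanishes unless $g$ fixes $e_s^{\Gb^{\circ F}}$, and then we may take $g\in N$ by
Lemma \ref{le:frattini}. The right action of $g$ is then an isomorphism of $\OC\Gb^{\circ F}$-modules
$M^\circ\to gM^\circ$. By Step 1, $\OC N^\circ eg$ maps bijectively onto the summand indexed by $g$.
\end{proof}

\section{Splendid Rickard equivalence and local structure}\label{se:splendid}

We first explain why the variety $\Yb_\Pb$ has to be modified. We then choose $\Pb$ in
\S\ref{se:stable} and $\Eb$ in \S\ref{se:dimension}, and prove Theorem \ref{th:main} and
Corollary \ref{co:aut}.

\subsection{An obstruction in the homotopy category}
The complex $\GG(\Yb_\Pb,\OC)e$ remembers the dimensions of the varieties $\Yb_\Pb^{\Delta Q}$. The
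relevance of these dimensions when comparing two such complexes was noticed in \cite[\S 3]{Ru2}. They
need not be invariant under $N$.

\begin{contre}\label{ex:counter}
Let $\Gb=\SL_4$, split over $\FM_q$ with $q$ odd, and let $\ell$ be an odd prime divisor of $q-1$; for
instance, $q=7$ and $\ell=3$. Let $\Tb$ be a maximal torus on which, in suitable coordinates,
$F(t_1,t_2,t_3,t_4)=(t_2^q,t_1^q,t_3^q,t_4^q)$. Then
$$\Tb^F=\{(x,x^q,y,z)\mid x\in\FM_{q^2}^\times,\ y,z\in\FM_q^\times,\ x^{q+1}yz=1\}.$$
Let $\eta$ be the character of order $2$ of $\FM_q^\times$. As $q+1$ is even, there is a character
$\chi$ of $\FM_{q^2}^\times$ of $2$-power order with $\chi(x)^{q-1}=\eta(x^{q+1})$. Put
$\theta(x,x^q,y,z)=\chi(x)\eta(y)$. For the coroots attached to the pairs $12$, $13$, $14$ and $34$, the
character $\theta\circ\nu_{\alpha^\vee}$ of $\FM_{q^2}^\times$ (with $d=2$) is $\chi^{1-q}$, $\chi^q$,
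$\chi$ and $\chi^{q-1}$ respectively. None is trivial, so $\Phi^\vee(\theta)=\varnothing$ and $\Lb=\Tb$.
The permutation $(12)(34)$ commutes with $F$ and fixes $\theta$, so it is induced by some $n\in N$.

Let $\Pb$ be the Borel subgroup given by the ordering $1,3,2,4$ of the coordinates. Then $F(\Pb)$ is
given by $2,3,1,4$. Let $\xi\in\FM_q^\times$ have order $\ell$, let $Q$ be generated by
$(\xi,\xi,\xi,\xi^{-3})$ and let $Q'={}^nQ$. The two orderings disagree on three pairs in $\{1,2,3\}$ and
on one pair in $\{1,2,4\}$. So $\dim\Yb_\Pb^{\Delta Q}=3$ and $\dim\Yb_\Pb^{\Delta Q'}=1$. Put
$D=\GG(\Yb_\Pb,\OC)e$. Since $\Tb^F$ is abelian, $\br_Q(e)$ and $\br_{Q'}(e)$ are the reduction of $e$. By
(R1) and (R3), $\Br_{\Delta Q}(D)$ has cohomology in degree $3$ only and $\Br_{\Delta Q'}(D)$ in degree
$1$ only. Neither is acyclic, as Deligne-Lusztig characters have non-zero degree.

If $D$ were homotopy equivalent to the restriction of a complex of $(\OC\Gb^F,\OC N)$-bimodules, the
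action of $(n,n^{-1})$ would identify the cohomology groups of these two Brauer quotients. So the first
assertion of \cite[Theorem 1.1]{BDR} fails for this $\Pb$. The argument of \cite{BDR} breaks down in
the proof of their Theorem A.4, which overlooks the twisted diagonal subgroups, such as the graph of
$n:Q\to Q'$. Theorem \ref{th:criterion} below will serve as a substitute.
\end{contre}

\subsection{Stable parabolic subgroups}\label{se:stable}
When $\Gb$ is disconnected, $\ell$ may divide $|\bar N|$. The next result deals with this. It uses both
the minimality of $\Lb^*$ and the fact that $s$ is an $\ell'$-element.

\begin{prop}\label{pr:stable}
Every $\ell$-subgroup $S$ of $N$ normalizes an element of $\PC$.
\end{prop}

\begin{proof}
Fix $(\Tb,\theta)\in\XC$. Since $S$ stabilizes $\XC$, the stabilizer of $\theta^Y$ in the finite group
$N_{\Lb S}(\Tb)/\Tb$ maps onto $\Lb S/\Lb$. So does a Sylow $\ell$-subgroup $S'$ of that stabilizer. It is
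enough to find an $S'$-invariant linear form $v$ on $\RM\Phi^\vee$ with
$\Phi^\vee\cap\ker v=\Phi_\Lb^\vee$: the group generated by $\Lb$ and the $\Ub_\alpha$ with
$v(\alpha^\vee)>0$ is then in $\PC$ and is normalized by $\Lb S$.

Let $R$ be the set of coroots killed by all the $S'$-invariant forms that kill $\Phi^\vee(\theta)$. It is
an $S'$-stable root system, and $R=\Phi^\vee\cap\ker v$ for a generic such form $v$. By
\eqref{eq:minimal}, we have $\Phi_\Lb^\vee\subset R$, and we must show that $\Phi^\vee(\theta)$ spans
$\RM R$. Invariant forms on $\RM R$ extend to invariant forms on $\RM\Phi^\vee$. Therefore:
\begin{itemize}
\item[$(*)$] An $S'$-invariant linear form on $\RM R$ that kills $\Phi^\vee(\theta)$ is zero.
\end{itemize}

As $\theta$ has order prime to $\ell$, we may view $\theta^Y$ as taking its values in $\ZM_{(\ell)}/\ZM$.
Its restriction to $\ZM R$ factors through the group of $S'$-coinvariants, whose torsion subgroup is an
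$\ell$-group. So it factors through a free quotient of that group, and it lifts to an $S'$-invariant
morphism $x:\ZM R\to\ZM_{(\ell)}$. We have $\Phi^\vee(\theta)=\{a\in R\mid x(a)\in\ZM\}$.

Cut the dual of $\RM R$ by the affine hyperplanes $a=i$, for $a\in R$ and $i\in\ZM$. The direction of the
facet containing $x$ is the annihilator of $\Phi^\vee(\theta)$, so we must show that this facet is a
point. It is a product of open simplices, one for each irreducible component of $R$. Fix a component,
with stabilizer $S_1$ in $S'$. Let $\tau$ be its simplex and $x_1\in\tau$ the component of $x$.

The group $S_1$ fixes $x_1$ and permutes the vertices of $\tau$. It fixes no non-zero vector in the
direction of $\tau$, since the sum of the $S'/S_1$-translates of such a vector would contradict $(*)$.
The barycenter of each orbit of vertices is therefore $x_1$. So $S_1$ is transitive on the vertices,
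their number $m$ is a power of $\ell$, and $x_1$ is the barycenter of $\tau$.

Choose an alcove of this component having $\tau$ as a face. Its walls are defined by affine functions
$\phi_j=a_j+i_j$, with $a_j\in R$ and $i_j\in\ZM$, such that $\sum_jc_j\phi_j=1$ for some positive
integers $c_j$. If the wall $\phi_j=0$ is opposite to a vertex of $\tau$, then
$\phi_j(x_1)=1/(mc_j)$. This number lies in $\ZM_{(\ell)}$, so $m=1$.
\end{proof}

\subsection{Dimensions of fixed point sets}\label{se:dimension}
We fix a Sylow $\ell$-subgroup $S$ of $N$ and a parabolic subgroup $\Pb=\Vb\rtimes\Lb$ in $\PC$
normalized by $S$. We put $N_1=N_0S$. This group normalizes $\Pb$ and has index prime to $\ell$ in $N$.

Given a half $x$ of $\om\in\Omega$, we put $\delta(x)=|x\setminus F(x)|$.

\begin{lem}\label{le:parity}
If a subgroup $D$ of $A_\om$ stabilizes the halves $x$ and $y$, then
$\delta(x)\equiv\delta(y)\pmod{2|D|}$.
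\end{lem}

\begin{proof}
The group $D$ acts freely on $\om$, and $x/D$ and $y/D$ are halves of $\om/D$. So we may assume $D=1$.
The number $|x\setminus y|$ counts the pairs $\pm\rho$ on which $x$ and $y$ differ. Hence, modulo $2$,
$$|x\setminus F(x)|\equiv|x\setminus y|+|y\setminus F(y)|+|F(y)\setminus F(x)|
\equiv|y\setminus F(y)|,$$
as required.
\end{proof}

\begin{prop}\label{pr:dimension}
There are a finite-dimensional representation $\Eb$ of $N_1$ over $\FM$ and an integer-valued function
$f$ on the $\ell$-subgroups of $N$, constant on $N$-conjugacy classes, such that
$$\dim\Yb_\Pb^{\Delta Q}+2\dim\Eb^Q=f(Q)\qquad\text{for all $\ell$-subgroups $Q$ of $N_1$.}$$
\end{prop}

\begin{proof}
For an $\ell$-subgroup $Q$ of $N$ and $\rho\in\Sigma$, put
$\mu_Q(\rho)=\dim C_{\Ub_\rho}(Q_\rho)/[Q:Q_\rho]$. As $F$ is bijective and commutes with $Q$, we have
$\mu_Q(F(\rho))=\mu_Q(\rho)$. By \cite[Proposition 3.4]{BDR}, the groups $C_{\Ub_{\pm\rho}}(Q_\rho)$ are
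the unipotent radicals of two parabolic subgroups of $C_{\Lb_\rho}(Q_\rho)$ with the same Levi
complement, so $\mu_Q(-\rho)=\mu_Q(\rho)$. We may therefore write $\mu_Q(\om)$, for $\om\in\Omega$.

Since $Q$ is a $p'$-group, dimensions of fixed points can be computed in the Lie algebra. For a
$Q$-stable subset $I$ of $\Sigma$, we get
\begin{equation}\label{eq:fixed}
\dim\Bigl(\bigoplus_{\rho\in I}\Lie\Ub_\rho\Bigr)^Q=\sum_{\om\in\Omega}|I\cap\om|\,\mu_Q(\om).
\end{equation}
If $Q\le N_1$, then (R3) gives
\begin{equation}\label{eq:dimY}
\dim\Yb_\Pb^{\Delta Q}=\dim\bigl(\Lie\Vb/\Lie(\Vb\cap F(\Vb))\bigr)^Q
=\sum_{\om\in\Omega}\delta(\om_\Pb)\,\mu_Q(\om).
\end{equation}

Choose one $\om$ in each $N$-orbit of $\Omega$. By Proposition \ref{pr:stable}, some half $y_\om$ of $\om$
is stable under a Sylow $\ell$-subgroup of $N_\om$. The image of $N_\om$ in $A_\om$ is abelian, so
$y_\om$ is stable under every $\ell$-subgroup of $N_\om$. For each other element $\om'$ of the orbit, let
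$y_{\om'}\subset\om'$ be an $N$-translate of $y_\om$. It has the same property. For all $\om\in\Omega$,
put $a_\om=\delta(y_\om)+2|\om|$. This is constant on $N$-orbits, so
$$f(Q)=\sum_{\om\in\Omega}a_\om\,\mu_Q(\om)$$
is constant on $N$-conjugacy classes.

Let $r_\om$ be the order of the image of $S_\om$ in $A_\om$. It divides $|\om|$. This image stabilizes
$y_\om$ and $\om_\Pb$, so Lemma \ref{le:parity} gives $a_\om=\delta(\om_\Pb)+2r_\om b_\om$ for an integer
$b_\om\ge0$. Both $r_\om$ and $b_\om$ are constant on $S$-orbits. Let $\om$ run over representatives of
the $S$-orbits in $\Omega$, choose $\rho_\om\in\om$ for each, and put
$$\Eb=\bigoplus_\om\Bigl(\bigoplus_{\rho\in S\cdot\rho_\om}\Lie\Ub_\rho\Bigr)^{\oplus b_\om},$$
with the adjoint action of $N_1$. The orbit $S\cdot\rho_\om$ meets each $S$-translate of $\om$ in $r_\om$
elements. By \eqref{eq:fixed}, $\dim\Eb^Q=\sum_{\om\in\Omega}r_\om b_\om\mu_Q(\om)$ for $Q\le N_1$.
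Together with \eqref{eq:dimY}, this is the required equality. It also shows that $f$ takes integer
values, since every $\ell$-subgroup of $N$ is conjugate to a subgroup of $S$.
\end{proof}

\subsection{The equivalences}

\begin{proof}[Proof of Theorem \ref{th:main}]
We keep the notations of \S\ref{se:dimension} and use the terminology of the appendix. Put
$X=\Gb^F\times N^\opp$ and $X_1=\Gb^F\times N_1^\opp$. For an $\ell$-subgroup $R$ of $X$, let $f(R)$ be the
value of $f$ on the second projection of $R$. The group $X_1$ acts on $\Yb_\Pb\times\Eb$, with $\Gb^F$
acting trivially on $\Eb$. Let
$$C_1=\GG(\Yb_\Pb\times\Eb,\OC)^\red e.$$

\smallskip
$\bullet$ {\em Step 1}: The complex $C_1$ is $f$-pure and splendid. By (R3), $\Br_R(C_1)$ is acyclic unless
$R$ is $(\Gb^F\times1)$-conjugate to $\Delta Q$ for some $Q\le N_1$. It follows that $C_1$ is splendid,
exactly as in \cite[Corollary 3.8]{BDR}. For $R=\Delta Q$, the K\"unneth formula gives
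$$H^i(\Br_{\Delta Q}C_1)\simeq
\Hrm_c^{i-2\dim\Eb^Q}\bigl(\Yb_{C_\Vb(Q)}^{C_\Gb(Q)},k\bigr)\br_Q(e).$$
By (R1), (R4) and Proposition \ref{pr:dimension}, this vanishes for $i\neq f(Q)$. Moreover, $H(C_1)$ is
$M_\Pb$, with $N_1$ acting by right multiplication.

\smallskip
$\bullet$ {\em Step 2}: Extension to $X$. Endow $M_\Pb$ with the action of Proposition \ref{pr:action}. As
$\Th_{\Pb,\Pb}=\Id$, its restriction to $N_1$ is right multiplication twisted by $\lambda^{-1}$. So
$\lambda$ restricts to a linear character of the $\ell$-group $N_1/N_0$, and its reduction to $k$ is
trivial there. Hence $\Res^X_{X_1}kM_\Pb\simeq kH(C_1)$. Lemma \ref{le:extend} provides an $f$-pure direct
summand $C$ of $\Ind_{X_1}^XC_1$ such that $kH(C)\simeq kM_\Pb$ and $\Res^X_{X_1}C$ is homotopy equivalent
to $C_1$. The complex $C$ is splendid and $C=Ce$. The summand $(1-e_s^{\Gb^F})C$ is $f$-pure and acyclic,
hence contractible by Lemma \ref{le:pure}, and we discard it.

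Put $M=H(C)$. Its restriction to $\Gb^F\times(\Lb^F)^\opp$ is $M_\Pb$. By means of $\Th$, it is isomorphic
to $M_{\Pb'}$ for every $\Pb'\in\PC$.

\smallskip
$\bullet$ {\em Step 3}: Equivalences. By Theorem \ref{th:morita}, $kM\simeq kM_\Pb$ induces a Morita
equivalence. So (a) and (b) follow from Theorem \ref{th:criterion}. The statement on defect groups and
Brauer categories holds for any splendid Rickard equivalence \cite[Theorem 19.7]{Pu}.

\smallskip
$\bullet$ {\em Step 4}: Sources. Let $W$ be a source of an indecomposable summand of $M$. By
Lemma \ref{le:pure}, $\End_\OC(M)$ is an $\ell$-permutation $\OC X$-module. So $W$ is an indecomposable
endopermutation module with full vertex, and its rank is prime to $\ell$.

Put $\Eb'=\Lie\Vb/\Lie(\Vb\cap F(\Vb))\oplus\Eb\oplus\Eb$. By \eqref{eq:dimY}, we have
$\dim\Eb'^{\,Q}=f(Q)$ for $Q\le N_1$. So $\GG(\Eb',\OC)$ is a $2f$-pure complex of $\OC X_1$-modules whose
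cohomology is the trivial module. The complex $C_1\otimes_\OC C_1$ is $2f$-pure too. By
Lemma \ref{le:pure}, $M\otimes_\OC M$ is an $\ell$-permutation module for $X_1$, hence for $X$. So
$W\otimes_\OC W$ is a permutation module of rank prime to $\ell$, and it has a trivial summand. The class
of $W$ in the Dade group is thus its own inverse, that is, $W\simeq W^*$.
\end{proof}

\begin{rema}
If $Q\mapsto\dim\Yb_\Pb^{\Delta Q}$ takes equal values on $N$-conjugate subgroups of $N_1$, the proof works
with $\Eb=0$. This is the case for all $\Pb$ when $N=\Lb^F$. So Counter-example \ref{ex:counter} does not
affect the splendid equivalence stated in \cite{BDR} in the setting of \cite{BR}.
\end{rema}

\subsection{Automorphisms}
We use restriction of scalars to turn field automorphisms into algebraic ones. Its use for
Deligne-Lusztig varieties goes back to Digne \cite{Di}, and it was brought to the Jordan decomposition by
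Ruhstorfer \cite{Ru2}.

\begin{proof}[Proof of Corollary \ref{co:aut}]
Let $\mathcal A$ be the group of permutations of $\Gb$ generated by its bijective endomorphisms. We have
$\mathcal A=\mathcal A_0\rtimes\langle F_0\rangle$, where $\mathcal A_0$ is the group of algebraic
automorphisms and $F_0$ is the exceptional isogeny if there is one, and the split Frobenius endomorphism
over $\FM_p$ otherwise. Restriction to $\Gb^F$ induces an isomorphism
$C_{\mathcal A}(F)/\langle F\rangle\simeq\Aut(\Gb^F)$ \cite[\S 1.15 and \S 2.5]{GLS}. Let
$\deg:\mathcal A\to\ZM$ be the morphism with kernel $\mathcal A_0$ and $\deg F_0=1$, and let $r=\deg F>0$.

Let $\Hb$ be the group of sequences $(g_i)_{i\in\ZM}$ in $\Gb$ with $g_{i+r}=F(g_i)$. We make it an
algebraic group by means of the bijection $g\mapsto(F_0^{-i}(g_i))_{0\le i<r}$ with $\Gb^r$. Then
$g\mapsto F_0^{-i}(g_i)$ is a morphism for every $i\in\ZM$. The formula $F'(g)_i=g_{i+1}$ defines an
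endomorphism of $\Hb$, a power of which is a Frobenius endomorphism, and $\Hb^{F'}=\Gb^F$ is the group of
constant sequences.

Let $\tau\in C_{\mathcal A}(F)$ act on $\Hb$ by $(\tau g)_i=\tau(g_{i-\deg\tau})$. This is an algebraic
automorphism, since $F_0^{-i}\tau F_0^{i-\deg\tau}\in\mathcal A_0$. It commutes with $F'$, it induces $\tau$
on $\Gb^F$, and it is trivial for $\tau=F$. So $\Gamma$ acts on $\Hb$, extending the conjugation action of
$\Gb^F$. Put
$$\hat\Hb=(\Hb\rtimes\Gamma)/\{(g^{-1},g)\mid g\in\Gb^F\}$$
and let $F'$ act trivially on $\Gamma$. Then $\hat\Hb$ is reductive, $\hat\Hb^\circ=\Hb$ and
$\hat\Hb^{F'}=\Gamma$.

It remains to identify the data of Theorem \ref{th:main} for $\hat\Hb$. For an $F$-stable Levi subgroup
$\Mb$ of $\Gb$, let $\Mb'\subset\Hb$ be the Levi subgroup of sequences in $\Mb$, so that
$\Mb'^{F'}=\Mb^F$. For a parabolic subgroup $\Pb$ with Levi complement $\Mb$, let $\Pb'$ be defined by
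$g_i\in\Pb$ for $0\le i<r$. The map $g\mapsto g_0$ induces an equivariant universal homeomorphism
$\Yb_{\Pb'}\to\Yb_\Pb$. The same holds with $\Lb$ in place of $\Gb$. So a pair $(\Tb,\theta)$ and the pair
$(\Tb',\theta)$ give the same Deligne-Lusztig character. Two pairs are in the same rational series exactly
when their characters have a common constituent \cite[\S 14]{DM}. Hence the rational series of $\Hb$ and
$\Lb'$, with their idempotents, are those of $\Gb$ and $\Lb$.

The coroots of $\Hb$ relative to $\Tb'$ are indexed by $r$ copies of $\Phi^\vee$. The norm from
$\Tb'^{F'^{rd}}$ to $\Tb^F$ of a sequence $g$ supported on $i+r\ZM$ is $\prod_{j=0}^{d-1}F^j(g_i)$. So the
set $\Phi^\vee(\theta)$ for $\Hb$ consists of the $r$ copies of $\Phi^\vee(\theta)$, and $\Lb'$ satisfies
\eqref{eq:minimal}. Finally, $\tau$ stabilizes $\Lb'$ if and only if it stabilizes $\Lb$, so
$N_\Gamma(\Lb',e)=\Gamma_s$. The corollary is now Theorem \ref{th:main} for $(\hat\Hb,F')$.
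\end{proof}

\appendix
\section{About pure complexes of $\ell$-permutation modules}

Let $X$ be a finite group and let $f$ be an integer-valued function on its $\ell$-subgroups, constant on
conjugacy classes. We say that a bounded complex $C$ of $\ell$-permutation $\OC X$-modules is
{\em $f$-pure} if $H^i(\Br_RC)=0$ for all $\ell$-subgroups $R$ and all $i\neq f(R)$. The cohomology of $C$
is then concentrated in degree $f(1)$ and is free over $\OC$. We denote it by $H(C)$.

These complexes are the endosplit $\ell$-permutation resolutions of Rickard \cite[\S 7]{Ri2}; see also
\cite{Mi} for their description by Brauer quotients. The two lemmas below are variants of known properties
of those resolutions.

\begin{lem}\label{le:pure}
Let $C$ and $C'$ be $f$-pure. Then $\Hom_\OC(H(C),H(C'))$ is an $\ell$-permutation $\OC X$-module, homotopy
equivalent to the complex $\Hom^\bullet_\OC(C,C')$ of $\OC X$-modules. The functor $H$ is fully faithful on
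the homotopy category of $f$-pure complexes, and every morphism of $kX$-modules $kH(C)\to kH(C')$ lifts to
$\OC$.
\end{lem}

\begin{proof}
On $\ell$-permutation modules, the Brauer functor commutes with duals and tensor products. So
$D=\Hom^\bullet_\OC(C,C')$ is $0$-pure. By a theorem of Bouc (\cite{Bou}, see \cite[Lemma A.3]{BDR}), a
bounded complex of $\ell$-permutation $kX$-modules all of whose Brauer quotients have cohomology in degree
$0$ only is homotopy equivalent to its $H^0$. Indecomposable $\ell$-permutation modules remain
indecomposable over $k$, so $k(D^\red)$ has no contractible summand. Hence $D^\red$ is concentrated in
degree $0$. This is the first assertion. The second follows on taking $X$-fixed points. The last holds
because the fixed points of an $\ell$-permutation module map onto those of its reduction.
\end{proof}

\begin{lem}\label{le:extend}
Let $X_1$ be a subgroup of $X$ of index prime to $\ell$. Let $C_1$ be a complex of $\OC X_1$-modules that is
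pure for the restriction of $f$, and let $U$ be a $kX$-module with $\Res^X_{X_1}U\simeq kH(C_1)$. Then
$\Ind_{X_1}^XC_1$ has an $f$-pure direct summand $C$ such that $kH(C)\simeq U$ and $\Res^X_{X_1}C$ is homotopy
equivalent to $C_1$.
\end{lem}

\begin{proof}
Put $D=\Ind_{X_1}^XC_1$. The complex $\Br_R(D)$ is the direct sum of the complexes $\Br_{x^{-1}Rx}(C_1)$,
over the cosets $xX_1$ fixed by $R$. Since $f$ is constant on $X$-conjugacy classes, $D$ is $f$-pure. The
module $U$ is a direct summand of $\Ind_{X_1}^X\Res_{X_1}^XU\simeq kH(D)$. By Lemma \ref{le:pure}, the
algebra of chain endomorphisms of $D$ maps onto $\End_{kX}(kH(D))$. Lifting an idempotent, we obtain a
summand $C$ of $D$ with $kH(C)\simeq U$. By the same lemma, the isomorphism
$\Res^X_{X_1}kH(C)\simeq kH(C_1)$ lifts to $\OC$. The lift is an isomorphism by Nakayama's lemma, so it comes
from a homotopy equivalence.
\end{proof}

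\begin{theo}\label{th:criterion}
Let $N$ be a subgroup of a finite group $G$, and let $A$ and $B$ be direct factors of the algebras $\OC G$
and $\OC N$. Let $f$ be an integer-valued function on the conjugacy classes of $\ell$-subgroups of $N$,
extended to $G\times N^\opp$ through the second projection. Let $C$ be an $f$-pure complex of
$(A,B)$-bimodules whose terms are sums of modules with a vertex in $\Delta N$.

If $kH(C)$ induces a Morita equivalence between $kA$ and $kB$, then $H(C)$ induces a Morita equivalence and
$C$ induces a splendid Rickard equivalence between $A$ and $B$.
\end{theo}

\begin{proof}
The lattice $H(C)$ is projective on each side, because its reduction is. Its endomorphism algebras on each
side thus commute with reduction, and it induces a Morita equivalence by Nakayama's lemma.

We identify $N^\opp$ with $N$. Then $U=\End^\bullet_\OC(C)$ is a complex of modules for $G\times N\times N$,
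whose terms are summands of permutation modules on sets where $G$ acts freely. Put
$D=U^G=\End_A^\bullet(C)$. Let $R$ be an $\ell$-subgroup of $N\times N$, with projections $R_1$ and $R_2$,
and put $h(R)=f(R_2)-f(R_1)$. For a morphism $\phi:R\to G$, let $R_\phi\subset G\times N\times N$ be its
graph. The inclusions $D^R\subset U^{R_\phi}$ induce a map
$$\Br_R(D)\longrightarrow\bigoplus_\phi\Br_{R_\phi}(U)^{C_G(\phi(R))},$$
where $\phi$ runs over representatives of the $G$-conjugacy classes of morphisms. This map is an isomorphism.
Indeed, by naturality it suffices to check this when $U$ is the permutation module on a set where $G$ acts
freely. Each point of an $R$-stable $G$-orbit is then fixed by a unique graph $R_\phi$, the class of $\phi$
depends only on the orbit, and the points of the orbit fixed by $R_\phi$ form one orbit under $C_G(\phi(R))$.
So the map is a bijection on the bases of orbit sums.

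Since $C$ is $f$-pure, $\Br_{R_\phi}(U)$ has cohomology in degree $h(R)$ only. It is a bounded complex of
projective $kC_G(\phi(R))$-modules, so it splits, and its fixed points have cohomology in that degree only.
Thus $D$ is $h$-pure, with $H(D)=B$.

Suppose that $\Br_R(D)$ is not acyclic. Then neither is $\Br_R(\End^\bullet_\OC(D))$, and Lemma \ref{le:pure}
shows that $\Br_R(\End_\OC(B))\neq0$. As $B$ is a summand of the permutation module $\OC N$, we get
$\Br_R(B)\neq0$, so $R$ fixes an element of $N$. Then $R_1$ and $R_2$ are conjugate in $N$, and $h(R)=0$. We
have shown that $D$ is $0$-pure. By Lemma \ref{le:pure}, the quasi-isomorphism $B\to D$ is a homotopy
equivalence.

We finish with the argument of \cite[Theorem 2.1]{Ri2}. The algebras $A$ and $B$ are symmetric, so
$D\simeq C^*\otimes_AC$, and $D'=C\otimes_BC^*$ is isomorphic to $\End^\bullet_{B^\opp}(C)$. The adjunction
maps $A\to D'$ and $D'\to A$ are quasi-isomorphisms, so $D'\simeq A\oplus Z$ for some complex $Z$. Since $D$
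is homotopy equivalent to $B$, the complex $D'\otimes_AD'\simeq A\oplus Z\oplus Z\oplus(Z\otimes_AZ)$ is
homotopy equivalent to $A\oplus Z$. By the Krull-Schmidt theorem, $Z$ is contractible.
\end{proof}

\end{document}
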